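\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{Prop}{Main Proposition}
\newtheorem*{Cod}{Coding Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Symbolic extensions of $\cC^r$ maps without reparametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract :} We give a short proof of Burguet's theorem on the existence and the entropy of symbolic extensions of $\cC^r$ surface maps, $r>1$, including the sharp bound for local diffeomorphisms. Orbits are treated as the zeros of a system of equations and are counted with the theorems of Taylor, Sard and B\'ezout. Neither Pesin theory nor Yomdin--Gromov reparametrizations are needed. The proof works in every dimension, and it extends to all $r>1$ the bound obtained by Luo and Yang for $r\le 2$.\\

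\noindent\textbf{R\'esum\'e :} On donne une preuve courte du th\'eor\`eme de Burguet sur les extensions symboliques des applications $\cC^r$ des surfaces, $r>1$, avec la borne optimale pour les diff\'eomorphismes locaux. Elle repose sur les th\'eor\`emes de Taylor, Sard et B\'ezout, n'utilise ni th\'eorie de Pesin ni reparam\'etrisation, et vaut en toute dimension.

\section{Introduction}

Let $T$ be a continuous self-map of a compact metric space $X$. A \emph{symbolic extension} of $(X,T)$ is a two-sided subshift $(Y,S)$ on finitely many symbols together with a factor map $\pi:(Y,S)\to(X,T)$. (When $T$ is not onto, factor maps from invertible systems are understood to be onto $\bigcap_nT^nX$, which carries all invariant measures.) The infimum of $h_{top}(S)$ over all symbolic extensions is written $h_{sex}(T)$. Boyle and Downarowicz \cite{BD} showed that this number is governed by the entropy that invariant measures carry below a given scale.

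For maps of compact manifolds the answer depends on the smoothness. One has $h_{sex}=h_{top}$ for $\cC^\infty$ maps \cite{Buz,BFF}, whereas a $\cC^1$ map may have no symbolic extension \cite{DN}. Put $R(T)=\lim_n\frac1n\log^+\sup_x\|D_xT^n\|$. Downarowicz and Newhouse \cite{DN} conjectured that $h_{sex}(T)\le\frac{rd}{r-1}R(T)$ for $\cC^r$ maps in dimension $d$. Downarowicz and Maass \cite{DM} settled the case $d=1$. On surfaces, after treating $\cC^2$ diffeomorphisms \cite{B11}, Burguet \cite{B12} proved for every $r>1$ that $h_{sex}(T)-h_{top}(T)$ is at most $\frac{4R(T)}{r-1}$, and at most $\frac{R(T)}{r-1}$ for local diffeomorphisms. His theorem is contained in the case $d=2$ of the following one.

\begin{theo}\label{intro}
Let $T$ be a $\cC^r$ self-map of a compact manifold of dimension $d$, where $r>1$ is a real number. Then $T$ has a symbolic extension, and
$$h_{sex}(T)\le h_{top}(T)+\frac{d\,R(T)}{r-1}.$$
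For a local diffeomorphism the bound improves to
$$h_{sex}(T)\le h_{top}(T)+\frac{(d-1)R(T)}{r-1}.$$
\end{theo}

Since $h_{top}(T)\le dR(T)$, this also gives the conjectured inequality. To our knowledge, for $r>2$ that inequality had been obtained only in dimension at most three.

The proof in \cite{B12} reduces to ergodic measures and sorts them by the signs of their Lyapunov exponents. For saddle measures, Pesin theory bounds the local entropy by the growth of curves \cite{New}, and the curves are reparametrized inductively using the Yomdin--Gromov algebraic lemma \cite{Y87,Gr}. Measures without negative exponents require a separate theorem \cite{B10}. Burguet and Liao \cite{BL} reached diffeomorphisms of three-manifolds with the same reparametrization lemma, and a later form of that lemma is in \cite{B24}.

The work closest to ours is that of Luo and Yang \cite{LY}, who proved the first inequality of Theorem \ref{intro} for $1<r\le2$. They cover a Bowen ball at finer and finer scales, and bound the cost of each step by the number of small singular values of the linearized orbit operator $(v_i)\mapsto(v_{i+1}-DT\,v_i)$. We use this scheme and their determinant inequality, which we reprove as Lemma \ref{det}. Their approximation is linear, so it gains nothing from smoothness beyond $\cC^2$. On surfaces it gives the gap $2R(T)/\min(r-1,1)$. This implies Burguet's first bound only for $r\le3$, and it does not imply the second.

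We add three things in order to get the whole theorem.
\begin{itemize}
\item A covering estimate for the approximate zeros of a polynomial map (Lemma \ref{poly}) replaces the covering of a ball in a linear subspace.
\item At scale $e^{-j^{10}}$ we observe an orbit only once every $j^8$ steps. This makes the very crude constants of that estimate summable over all scales.
\item For a local diffeomorphism, dilating the charts along an orbit removes the smallest singular value from the bound.
\end{itemize}
All invariant measures are treated at once, with no ergodic theorem, invariant manifold or reparametrization. Beyond textbook facts we rely only on the abstract theory of \cite{BD}, as the earlier proofs do.

Section \ref{prel} recalls that theory and fixes notation. In Section \ref{stat} we derive the theorem from an entropy inequality, which Section \ref{red} reduces to a Coding Lemma for sequences of maps of $\R^d$. Section \ref{tech} contains three elementary lemmas, and the Coding Lemma is proved in Section \ref{last}.

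\section{Preliminaries}\label{prel}

\subsection{Entropy and symbolic extensions}
We write $\cM(X,T)$ for the space of invariant Borel probability measures. For a finite Borel partition $\cP$ we write $H_\mu(\cP)$ for its Shannon entropy, $\cP^n=\bigvee_{i<n}T^{-i}\cP$, and $h(\mu,\cP)=\lim_n\frac1nH_\mu(\cP^n)$. The last quantity tends to the entropy $h(\mu)$ as the diameter of $\cP$ tends to zero. For a symbolic extension $\pi$, let $h^\pi_{ext}(\mu)$ be the supremum of the entropies of the invariant measures that project to $\mu$. An extension is \emph{principal} if it preserves the entropy of every invariant measure.

\begin{theo}[Boyle, Downarowicz]\label{sex}
\leavevmode
\begin{enumerate}
\item[(a)] Every system of finite topological entropy has a principal extension which is a homeomorphism of a zero-dimensional compact metric space.
\item[(b)] Let $(X,\tilde T)$ be such a homeomorphism, with finite topological entropy. Let $(\cP_k)_{k\ge0}$ be finite clopen partitions, each refining the previous one, with $\cP_0$ trivial and with diameters tending to zero. Put $h_k=h(\cdot,\cP_k)$. If $E$ is a bounded affine function on $\cM(X,\tilde T)$ and every $E-h_k$ is nonnegative and upper semicontinuous, then $E=h^\pi_{ext}$ for some symbolic extension $\pi$ of $(X,\tilde T)$.
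\end{enumerate}
\end{theo}

Both parts are in \cite{BD}, where (b) is Theorem 5.5; see also \cite{Dow,DZ}. For a noninvertible map, one first passes in (a) to the natural extension, which is principal. Recall also that $h_{k'}-h_k$ is upper semicontinuous for $k'\ge k$: it is the infimum over $n$ of the continuous functions $\nu\mapsto\frac1nH_\nu(\cP_{k'}^n|\cP_k^n)$.

\subsection{Singular values and Lyapunov exponents}
Vectors are measured in the Euclidean norm $|\cdot|$, also in product spaces. For a linear map $L$ between Euclidean spaces and $\eta>0$, let $\kappa(L,\eta)$ be the number of eigenvalues of $L^*L$ in $[0,\eta^2]$, with multiplicity. Equivalently, $\kappa(L,\eta)$ is the largest dimension of a subspace on which $|Lv|\le\eta|v|$.

Let $A$ be a linear map between $d$-dimensional Euclidean spaces, with singular values $s_1(A)\ge\dots\ge s_d(A)$. For $0\le\ell\le d$ put
$$\phi_\ell(A)=\sum_{k=1}^{\ell}\log^+s_k(A)=\max_{0\le k\le\ell}\log\|\Lambda^kA\|.$$
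This function is continuous, $\phi_\ell(A)\le\ell\log^+\|A\|$, and $\phi_\ell(AA')\le\phi_\ell(A)+\phi_\ell(A')$. The failure of additivity along a finite sequence is
$$\Delta_\ell\big((A_i)_{i<n}\big)=\sum_{i=0}^{n-1}\phi_\ell(A_i)-\phi_\ell(A_{n-1}\cdots A_0).$$

For a $\cC^1$ map $T$ of a compact Riemannian manifold $M$ and $\mu\in\cM(M,T)$, subadditivity shows that
$$\Sigma_\ell(\mu)=\lim_n\frac1n\int\phi_\ell(D_yT^n)\,d\mu(y)$$
exists. The function $\Sigma_\ell$ is affine and $0\le\Sigma_\ell\le\ell R(T)$. By Oseledets' theorem it is the integral of $\chi_1^++\dots+\chi_\ell^+$, where $\chi_1\ge\dots\ge\chi_d$ are the Lyapunov exponents. Only the definition will be used.

\subsection{Smoothness}
For $s>0$, a map is $\cC^s$ if its derivative of order $\lceil s\rceil-1$ is H\"older with exponent $s+1-\lceil s\rceil\in(0,1]$. For a map $u$ defined on $\R^d$, we let $\|u\|_{\cC^s}$ be the maximum of this H\"older constant and of the supremum norms of the derivatives of orders $0,\dots,\lceil s\rceil-1$.

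\section{Statements}\label{stat}

From now on $M$ is a compact Riemannian manifold of dimension $d$ and $T:M\to M$ is $\cC^r$ with $r>1$. In particular $h_{top}(T)$ is finite. We assume that
$$\ell=d,\qquad\text{or}\qquad \ell=d-1\ \text{ and $T$ is a local diffeomorphism.}$$

\begin{theo}\label{meas}
The system $(M,T)$ has a symbolic extension $\pi$ with $h^\pi_{ext}=h+\frac{\Sigma_\ell}{r-1}$.
\end{theo}

By the variational principle, the topological entropy of this extension is at most $h_{top}(T)+\frac{\ell R(T)}{r-1}$, and Theorem \ref{intro} follows. Theorem \ref{meas} rests on an inequality of the type introduced in \cite{DM}.

\begin{Prop}
There are a constant $c$, depending only on $d$ and $r$, and a number $\epsilon>0$, depending on $T$, with the following property. Let $(X,\tilde T)$ be a dynamical system and $\psi:X\to M$ a continuous map with $\psi\circ\tilde T=T\circ\psi$. Let $\cP$ be a finite Borel partition of $X$ whose atoms have $\psi$-images of diameter less than $\epsilon$. Then for all $\nu\in\cM(X,\tilde T)$, with $\mu=\psi_*\nu$,
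$$h(\mu)\le h(\nu,\cP)+\frac1{r-1}\left(\int\phi_\ell(D_yT)\,d\mu(y)-\Sigma_\ell(\mu)\right)+c.$$
\end{Prop}

\begin{proof}[Proof of Theorem \ref{meas}]
Take a principal extension $\psi:(X,\tilde T)\to(M,T)$ and partitions $\cP_k$ as in Theorem \ref{sex}. The function $E(\nu)=h(\nu)+\Sigma_\ell(\psi_*\nu)/(r-1)$ is bounded and affine, and $E\ge h_k$ for all $k$.

Fix $k$. For each $p\ge1$ choose $k_p\ge\max(k,p)$ so large that the Main Proposition for $T^p$ applies to $\cP_{k_p}$. Passing to the $p$-th iterates multiplies $h$ and $\Sigma_\ell$ by $p$, and multiplies $h(\nu,\cP_{k_p})$ by at most $p$. Since $h(\nu)=h(\psi_*\nu)$, we get
$$(E-h_k)(\nu)\le(h_{k_p}-h_k)(\nu)+\frac1{p(r-1)}\int\phi_\ell(D_yT^p)\,d\psi_*\nu(y)+\frac cp .$$
The right side is upper semicontinuous in $\nu$, and it converges pointwise to the left side as $p\to\infty$. So $E-h_k$ is an infimum of upper semicontinuous functions and is itself upper semicontinuous. Theorem \ref{sex}(b) gives a symbolic extension of $X$ with extension entropy $E$. Its composition with $\psi$ is the required extension.
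\end{proof}

\section{Bounding local entropy with a Coding Lemma}\label{red}

The next statement bounds the information needed to locate an orbit with arbitrary precision, given that it stays in a small ball.

\begin{Cod}
Fix $d\ge1$, $r>1$ and $K\ge1$. There is $\epsilon>0$, and for each $\delta>0$ there is a constant $C_\delta$, such that the following holds for all $n\ge1$. Let $f_0,\dots,f_{n-1}:\R^d\to\R^d$ be $\cC^r$ maps with $\|Df_i\|_{\cC^{r-1}}\le K$, and let
$$\Omega=\big\{x=(x_0,\dots,x_n)\ :\ x_{i+1}=f_i(x_i)\text{ for }i<n,\ \ |x_i|\le\epsilon\text{ for }i\le n\big\}.$$
Then $\Omega$ has a finite Borel partition $\cR$ such that
\begin{enumerate}
\item[(i)] $\max_i|x_i-x_i'|\le\delta$ whenever $x$ and $x'$ lie in the same atom;
\item[(ii)] for every Borel probability measure $m$ on $\Omega$,
$$H_m(\cR)\le\frac1{r-1}\int\Delta_d\big((D_{x_i}f_i)_{i<n}\big)\,dm(x)+\Big(2+\frac d{r-1}\Big)n+C_\delta.$$
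\end{enumerate}
\end{Cod}

\begin{proof}[Proof of the Main Proposition assuming the Coding Lemma]
\leavevmode

\emph{Step 1: charts.} Identify each $T_zM$ isometrically with $\R^d$. Multiply $\exp_{Tz}^{-1}\circ T\circ\exp_z$ by a fixed smooth cutoff function with small support, equal to $1$ near $0$. This gives maps $g_z:\R^d\to\R^d$ with $g_z(0)=0$ and $\|Dg_z\|_{\cC^{r-1}}\le K_0$, where $K_0\ge1$ is independent of $z\in M$. (If $M$ has a boundary, first extend $T$ to a neighborhood of $M$ in its double.)

If $\ell=d$, put $K=K_0$. If $\ell=d-1$, put $a=\frac12\min_zs_d(D_zT)>0$ and $K=K_0\max(1,1/a)$. Choose $\epsilon$ smaller than the number given by the Coding Lemma for $K$. Take it also so small that, on the ball $|u|<\epsilon$, the cutoff equals $1$, each $\exp_z$ is an embedding with $\|(D_u\exp_z)^{\pm1}\|\le2$, and, if $\ell=d-1$,
\begin{equation}\label{close}
\|D_ug_z-D_0g_z\|\le a.
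\end{equation}

Fix $n\ge1$ and $z\in M$, and write $g_i=g_{T^iz}$. Let $B_n(z)$ be the Bowen ball of points $y$ such that $T^iy$ is at distance less than $\epsilon$ from $T^iz$ for $0\le i\le n$. For $y\in B_n(z)$ put $u_i=\exp_{T^iz}^{-1}(T^iy)$ and $A_i=D_{u_i}g_i$. Then $|u_i|<\epsilon$ and $u_{i+1}=g_i(u_i)$. Reading a differential in the charts changes $\phi_\ell$ by at most $2d\log2$, so
\begin{equation}\label{chart}
\Delta_\ell\big((A_i)_{i<n}\big)\le\Delta_\ell\big((D_{T^iy}T)_{i<n}\big)+3dn.
\end{equation}

\emph{Step 2: dilation.} We find numbers $\lambda_0,\dots,\lambda_n\ge1$, independent of $y$, such that the points $x_i=\lambda_iu_i$ and the maps $f_i=\lambda_{i+1}g_i(\cdot/\lambda_i)$ satisfy
\begin{equation}\label{dil}
|x_i|\le\epsilon,\qquad\|Df_i\|_{\cC^{r-1}}\le K,\qquad
\Delta_d\big((D_{x_i}f_i)_{i<n}\big)\le\Delta_\ell\big((A_i)_{i<n}\big)+n\log3.
\end{equation}
For $\ell=d$ take $\lambda_i=1$. For $\ell=d-1$ put $a_i=\frac12s_d(D_0g_i)\ge a$ and
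$$\lambda_n=1,\qquad\lambda_i=\max(1,a_i\lambda_{i+1}),\qquad t_i=\lambda_{i+1}/\lambda_i\le1/a_i.$$
By \eqref{close} we have $|u_{i+1}|\ge a_i|u_i|$ and $a_i\le s_d(A_i)\le3a_i$. Hence $|x_i|\le\max(|u_i|,|x_{i+1}|)$, and the first claim in \eqref{dil} follows by descending induction. The second holds because $Df_i=t_iDg_i(\cdot/\lambda_i)$ with $t_i\le1/a$ and $\lambda_i\ge1$.

For the third, note that $D_{x_i}f_i=t_iA_i$ and $s_d(t_iA_i)\le3$. Thus
$$\phi_d(t_iA_i)-\log3\ \le\ \phi_{d-1}(t_iA_i)\ \le\ \phi_{d-1}(A_i)+(d-1)\log t_i.$$
The last inequality is clear if $t_i\ge1$. If $t_i<1$, then $\lambda_i>1$, so $t_i=1/a_i$; all singular values of $t_iA_i$ are then at least $1$, and equality holds. With $A=A_{n-1}\cdots A_0$, the product of the matrices $t_iA_i$ is $A/\lambda_0$, and
$$\phi_d(A/\lambda_0)\ge\phi_{d-1}(A/\lambda_0)\ge\phi_{d-1}(A)-(d-1)\log\lambda_0.$$
Sum the first display over $i$ and subtract the second. As $\sum_i\log t_i=-\log\lambda_0$, the dilation factors cancel and \eqref{dil} follows.

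\medskip
\emph{Step 3: entropy.} Embed $M$ in $\R^{2d+1}$ and let $\cQ$ be the partition of $M$ induced by a cubic grid. Choose $\delta>0$ such that every subset of $M$ of diameter at most $2\delta$ meets at most $2^{2d+1}$ atoms of $\cQ$.

By \eqref{dil}, the continuous map $y\mapsto(x_0,\dots,x_n)$ sends $B_n(z)$ into the set $\Omega$ of the Coding Lemma. Pull $\cR$ back by this map. By (i), and since $\lambda_i\ge1$, each atom of the resulting partition meets at most $2^{(2d+1)n}$ atoms of $\cQ^n$. So (ii), \eqref{chart} and \eqref{dil} give, for every probability measure $m$ on $B_n(z)$,
$$H_m(\cQ^n)\le\frac1{r-1}\int\Delta_\ell\big((D_{T^iy}T)_{i<n}\big)\,dm(y)+cn+C_\delta,$$
where $c$ depends only on $d$ and $r$.

The map $\psi$ sends each atom of $\cP^{n+1}$ into some $B_n(z)$. Apply the last inequality to the images of the conditional measures of $\nu$ on these atoms, and average. Since $\mu$ is invariant,
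\begin{align*}
H_\mu(\cQ^n)-H_\nu(\cP^{n+1})&\le H_\nu(\psi^{-1}\cQ^n\,|\,\cP^{n+1})\\
&\le\frac1{r-1}\int\big(n\,\phi_\ell(D_yT)-\phi_\ell(D_yT^n)\big)\,d\mu(y)+cn+C_\delta.
\end{align*}
Divide by $n$, let $n\to\infty$, and then let the mesh of the grid tend to zero.
\end{proof}

\section{Technical lemmas}\label{tech}

\subsection{A determinant inequality}
The first lemma is \cite[Lemma 3.1]{LY}. It is close in spirit to the way Craig and Simon \cite{CS} bound a density of states through the Thouless formula.

\begin{lem}\label{det}
Let $A_0,\dots,A_{n-1}$ be $d\times d$ matrices, and define $L:(\R^d)^{n+1}\to(\R^d)^n$ by $Lv=(v_{i+1}-A_iv_i)_{0\le i<n}$. Then $L$ is onto, and its nonzero singular values $\sigma_1,\dots,\sigma_{dn}$ satisfy
$$\sum_{l=1}^{dn}\log^+\frac1{\sigma_l}\le\Delta_d\big((A_i)_{i<n}\big)+dn.$$
\end{lem}

\begin{proof}
Put $A=A_{n-1}\cdots A_0$ and $Wv_0=(A_0v_0,A_1A_0v_0,\dots,Av_0)$. Then $L(v_0,v')=L_0(v'-Wv_0)$, where $L_0=L(0,\cdot)$ is triangular with ones on the diagonal. So $L$ is onto and
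$$\det(LL^*)=\det(\Id+WW^*)=\det(\Id+W^*W)\ge\det(\Id+A^*A)\ge e^{2\phi_d(A)}.$$
The determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks (the Hadamard--Fischer inequality). Therefore
$$\det(\Id+LL^*)\le\prod_{i<n}\det(2\,\Id+A_iA_i^*)\le\prod_{i<n}3^de^{2\phi_d(A_i)}.$$
To conclude, use $2\sum_l\log^+(1/\sigma_l)\le\sum_l\log(1+\sigma_l^{-2})=\log\det(\Id+LL^*)-\log\det(LL^*)$.
\end{proof}

\subsection{Where a polynomial map is bounded and expanding}
We use B\'ezout's inequality in the following form \cite[\S11.5]{BCR}: a system of $N$ real polynomial equations of degree at most $q$ in $N$ unknowns has at most $q^N$ nondegenerate solutions, that is, solutions at which the Jacobian matrix is invertible.

The next proof combines two classical devices. Components are counted by critical points, as in \cite{Mil}. A set is measured along an algebraic curve that meets all its slices, as in the quantitative Sard theorem \cite{Y83,DK}.

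\begin{lem}\label{alg}
Let $Q:\R^N\to\R^{N'}$ be a polynomial map of degree at most $q$, where $q\ge1$. Let $B\subset\R^N$ be an open ball, let $a>0$, and put $\beta=(4Nq)^N$. Then the open set
$$U=\{y\in B\ :\ |Q(y)|<a,\ \ |D_yQ\,v|>|v|\text{ for all }v\ne0\}$$
is covered by $\beta$ cubes of side $2aN'\beta$ with edges parallel to the axes.
\end{lem}

\begin{proof}
Let $y_0$ and $\rho$ be the center and the radius of $B$. The polynomial
$$g(y)=\big(\rho^2-|y-y_0|^2\big)\big(a^2-|Q(y)|^2\big)\det\big((D_yQ)^*D_yQ-\Id\big)$$
has degree at most $4Nq$, is positive on $U$, and vanishes on $\partial U$. So $G=\log g$ is smooth on the bounded set $U$ and tends to $-\infty$ at its boundary.

By Sard's theorem, $\nabla G:U\to\R^N$ has a regular value $w$. The function $G(y)-\langle w,y\rangle$ attains a maximum on each component of $U$. It does so at a nondegenerate solution of $\nabla g-gw=0$, because $\nabla g-gw=g\,(\nabla G-w)$. Hence $U$ has at most $\beta$ components. Each of them projects to an interval on each coordinate axis. It is therefore enough to show that the projection of $U$ on any axis, say the first, has measure at most $2aN'\beta$.

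Now take a regular value $(w_2,\dots,w_N)$ of $(\partial_2G,\dots,\partial_NG):U\to\R^{N-1}$. Its preimage $\Gamma$ is a smooth one-dimensional submanifold of $U$ (with $\Gamma=U$ if $N=1$). It meets every nonempty slice $U\cap\{y_1=s\}$, since $G(y)-\sum_{l\ge2}w_ly_l$ attains a maximum on that slice. So the measure of the projection is at most the length of $\Gamma$.

If $t$ is a regular value of the restriction to $\Gamma$ of a coordinate $Q_i$ of $Q$, the points of $\Gamma\cap\{Q_i=t\}$ are nondegenerate solutions of
$$Q_i=t,\qquad\partial_lg-w_lg=0\quad(2\le l\le N),$$
so there are at most $\beta$ of them. Almost every $t$ is a regular value. A unit tangent vector $\tau$ to $\Gamma$ satisfies $1<|DQ\,\tau|\le\sum_i|DQ_i\,\tau|$. Changing variables, we get
$$\mathrm{length}(\Gamma)\le\sum_{i=1}^{N'}\int_\Gamma|DQ_i\,\tau|=\sum_{i=1}^{N'}\int_{-a}^a\sharp\big(\Gamma\cap\{Q_i=t\}\big)\,dt\le2aN'\beta.$$
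\end{proof}

\subsection{Covering the approximate zeros of a polynomial map}
A \emph{$\delta$-cube} of $\R^N$ is a set $\delta\xi+[-\frac\delta2,\frac\delta2)^N$ with $\xi\in\Z^N$. The next lemma says that the approximate zeros at which the differential is small in only $k$ directions can be covered like a $k$-dimensional set.

\begin{lem}\label{poly}
Let $P:\R^N\to\R^{N'}$, with $N'\le N$, be a polynomial map of degree at most $q$. Let $B$ be an open ball of radius $\rho$, let $0<\delta\le\rho$, and let $\eta>0$. For $0\le k\le N$, the set
$$\{y\in B\ :\ |P(y)|\le\eta\delta,\ \ \kappa(D_yP,\eta)=k\}$$
meets at most $e^{CN^3}(\rho/\delta)^k$ of the $\delta$-cubes, where $C$ depends only on $q$.
\end{lem}

\begin{proof}
Replacing $P$ by $P(\delta\,\cdot)/(\eta\delta)$, we may assume that $\delta=\eta=1$. Let $y$ be a point of the set. Let $V$ be the $k$-dimensional space spanned by the eigenvectors of $(D_yP)^*D_yP$ with eigenvalue at most $1$.

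Write a basis of $V$ as the columns of an $N\times k$ matrix, and choose a set $J$ of $k$ rows whose minor has the largest modulus. By Cramer's rule, every coordinate of $u\in V$ is a combination of the coordinates $u_J=(u_l)_{l\in J}$ with coefficients in $[-1,1]$. Thus $|u|\le N|u_J|$. If $v=u+w$ with $u\in V$ and $w\perp V$, then $|w|\le|D_yP\,v|$, and so
$$|v|\le N|u_J|+|w|\le N|v_J|+(N+1)|D_yP\,v|.$$

Let $\xi\in\Z^J$ be a lattice point nearest to $y_J$, and put $Q_{J,\xi}(y')=3N\,(P(y'),\,y'_J-\xi)$. Then $|Q_{J,\xi}(y)|<6N^2$ and $|D_yQ_{J,\xi}\,v|>|v|$ for all $v\ne0$. So $y$ lies in the set $U$ that Lemma \ref{alg} attaches to $Q_{J,\xi}$, $B$ and $a=6N^2$. This set meets at most $\beta(24N^3\beta+2)^N$ unit cubes, and at most $2^N(2\rho+2)^k\le8^N\rho^k$ pairs $(J,\xi)$ occur. Since $\log\beta=N\log(4Nq)$, the lemma follows.
\end{proof}

\section{Coding orbits scale by scale : proof of the Coding Lemma}\label{last}

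We apply Lemma \ref{poly} to Taylor polynomials of the equations $x_{i+1}=f_i(x_i)$ and of their iterates. Bounding a number of orbits by the degree of polynomial equations goes back to \cite{AM,Gr2}, and the use of Taylor polynomials in entropy estimates to \cite{Y87}.

In this section $C$ and the constants in $O(\cdot)$ depend only on $d$, $r$ and $K$, and $C$ may change from line to line. Write $f_i^p=f_{i+p-1}\circ\dots\circ f_i$. By the chain and product rules, the linear operator $u\mapsto(u\circ f_i)\,Df_i$ on matrix-valued $\cC^{r-1}$ functions has norm at most $C$. Hence
\begin{equation}\label{iter}
\|Df_i^p\|_{\cC^{r-1}}\le e^{Cp}.
\end{equation}
For $x\in\Omega$, let $L_x$ be the operator of Lemma \ref{det} for the matrices $D_{x_i}f_i$, and let $\sigma_l(x)$ be its nonzero singular values. Its kernel has dimension $d$, so $\kappa(L_x,\eta)=d+\sharp\{l:\sigma_l(x)\le\eta\}$.

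\medskip
\emph{Step 1: the partitions.} For $j\ge1$ let $\delta_j=e^{-j^{10}}$, and let $\Theta_j$ be the set of multiples of $j^8$ in $\{0,\dots,n\}$. For a set of times $I$ write $x_I=(x_i)_{i\in I}$. Let $\cR_{j,I}$ be the finite partition of $\Omega$ according to the $\delta_j$-cube containing $x_I$, and put $\cR_j=\cR_{j,\Theta_j}$. The maps $f_i$ are $K$-Lipschitz, so two points $x,x'$ in the same atom of $\cR_j$ satisfy
\begin{equation}\label{diam}
\max_{0\le i\le n}|x_i-x_i'|\le\sqrt d\,K^{j^8}\delta_j.
\end{equation}

Fix a probability measure $m$ on $\Omega$ and an integer $j\ge2$, and put $p=j^8$. We estimate $H_m(\cR_j|\cR_{j-1})$. Split $\Theta_j$ into blocks $I$ of $j^3$ consecutive elements, the last block being possibly shorter. The number of blocks is $b\le nj^{-11}+1$.

\medskip
\emph{Step 2: one block.} Let $I$ be a block and $N=d\,\sharp I\le dj^3$. For every $x\in\Omega$, the point $x_I$ is a zero of the map
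$$F_I:\R^N\to\R^{N-d},\qquad F_I(y)=\big(y_{i+p}-f_i^p(y_i)\big)_{i,\,i+p\in I}.$$
Let $Z$ be an atom of $\cR_{j-1}$ and pick $z\in Z$. By \eqref{diam}, the points $x_I$ with $x\in Z$ lie in the open ball $B$ with center $z_I$ and radius
$$\rho_j=dj^2K^{p}\delta_{j-1}\ge\delta_j.$$
Let $P$ be the Taylor polynomial of $F_I$ at $z_I$ of degree $\lceil r\rceil-1$. Taylor's formula for each $f_i^p$, together with \eqref{iter}, gives on $B$
$$\|DF_I-DP\|\le e^{Cp}\rho_j^{r-1},\qquad|F_I-P|\le e^{Cp}\rho_j^r.$$
With this value of $C$, put $\eta_j=e^{Cp}\rho_j^r/\delta_j$. The two errors are then at most $\eta_j$ and $\eta_j\delta_j$. So for $x\in Z$,
$$|P(x_I)|\le\eta_j\delta_j,\qquad\kappa(D_{x_I}P,\eta_j)\le\kappa(D_{x_I}F_I,2\eta_j).$$

Divide $Z$ according to the value $k$ of $\kappa(D_{x_I}P,\eta_j)$; this costs entropy at most $\log(N+1)$. By Lemma \ref{poly}, the piece with value $k$ meets at most $e^{Cj^9}(\rho_j/\delta_j)^k$ atoms of $\cR_{j,I}$. Averaging over $k$ and $Z$, we obtain
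\begin{equation}\label{block}
H_m(\cR_{j,I}|\cR_{j-1})\le\log\frac{\rho_j}{\delta_j}\int\kappa(D_{x_I}F_I,2\eta_j)\,dm(x)+Cj^9.
\end{equation}
The definitions of $\rho_j$ and $\eta_j$ also give
\begin{equation}\label{asym}
\log\frac{\rho_j}{\delta_j}=j^{10}-(j-1)^{10}+O(j^8),\qquad
\log\frac1{2\eta_j}=(r-1)j^{10}+O(j^9).
\end{equation}

\medskip
\emph{Step 3: joining the blocks.} We claim that for $x\in\Omega$ and $\eta>0$,
\begin{equation}\label{glue}
\sum_I\kappa(D_{x_I}F_I,\eta)\le\kappa(L_x,\eta)+d(b-1)=\sharp\{l:\sigma_l(x)\le\eta\}+db.
\end{equation}
For each block take a subspace $V_I\subset(\R^d)^I$ of maximal dimension on which $|D_{x_I}F_I\,v|\le\eta|v|$. In $\bigoplus_IV_I\subset(\R^d)^{\Theta_j}$, impose the relation $v_{i+p}=D_{x_i}f_i^p\,v_i$ whenever $i$ and $i+p$ lie in different blocks. This defines a subspace $V$ of codimension at most $d(b-1)$.

Extend $v\in V$ to $\tilde v\in(\R^d)^{n+1}$ by setting $\tilde v_{i+1}=D_{x_i}f_i\,\tilde v_i$ whenever $i+1\notin\Theta_j$. The only entries of $L_x\tilde v$ that can be nonzero are the vectors $v_{i+p}-D_{x_i}f_i^p\,v_i$ with $i$ and $i+p$ in the same block. Therefore
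$$|L_x\tilde v|^2=\sum_I|D_{x_I}F_I\,v_I|^2\le\eta^2|v|^2\le\eta^2|\tilde v|^2.$$
The map $v\mapsto\tilde v$ is linear and injective, so $\dim V\le\kappa(L_x,\eta)$. This proves \eqref{glue}.

Since $\cR_j=\bigvee_I\cR_{j,I}$, we may sum \eqref{block} over the blocks. Using \eqref{glue}, the bound on $b$, and $\log(\rho_j/\delta_j)=O(j^9)$, we get
\begin{equation}\label{step}
H_m(\cR_j|\cR_{j-1})\le\log\frac{\rho_j}{\delta_j}\int\sharp\{l:\sigma_l(x)\le2\eta_j\}\,dm(x)+C_1\Big(\frac n{j^2}+j^9\Big),
\end{equation}
where $C_1$ depends only on $d$, $r$ and $K$.

\medskip
\emph{Step 4: summing over the scales.} Define $\theta>1$ by $(\theta^2-1)\,d\,(1+\log K)=r-1$. By \eqref{asym} there is $j_0\ge1$, depending only on $d$, $r$ and $K$, such that $C_1\sum_{j>j_0}j^{-2}\le1$ and, for all $j>j_0$,
$$\log\frac{\rho_j}{\delta_j}\le\theta\big(j^{10}-(j-1)^{10}\big),\qquad j^{10}\le\frac\theta{r-1}\log\frac1{2\eta_j}.$$
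Let $\sigma>0$. Every $j>j_0$ with $\sigma\le2\eta_j$ satisfies $j^{10}\le\frac\theta{r-1}\log^+\frac1\sigma$. Comparison with a telescoping sum gives
\begin{equation}\label{tele}
\sum_{j>j_0\,:\ \sigma\le2\eta_j}\log\frac{\rho_j}{\delta_j}\le\frac{\theta^2}{r-1}\log^+\frac1\sigma.
\end{equation}

Set $\epsilon=\delta_{j_0}/3$, so that $\cR_{j_0}$ is the trivial partition. Given $\delta>0$, choose $j_1>j_0$ with $\sqrt d\,K^{j_1^8}\delta_{j_1}\le\delta$, and put $\cR=\cR_{j_1}$ and $C_\delta=C_1j_1^{10}$. Property (i) follows from \eqref{diam}. By \eqref{step}, \eqref{tele} and Lemma \ref{det},
\begin{align*}
H_m(\cR)\le\sum_{j=j_0+1}^{j_1}H_m(\cR_j|\cR_{j-1})
&\le\frac{\theta^2}{r-1}\int\sum_l\log^+\frac1{\sigma_l(x)}\,dm(x)+n+C_\delta\\
&\le\frac{\theta^2}{r-1}\int\Big(\Delta_d\big((D_{x_i}f_i)_{i<n}\big)+dn\Big)\,dm(x)+n+C_\delta.
\end{align*}
(The first inequality does not require the partitions to be nested.) The last integrand is at most $dn(1+\log K)$. By the choice of $\theta$, replacing $\theta^2$ by $1$ therefore costs at most $n$. This gives (ii), and completes the proof of the Coding Lemma and of Theorems \ref{intro} and \ref{meas}.\hfill$\square$

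\end{document}
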